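\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\let\Re\undefined
\let\Im\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
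\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A Weyl-type bound for $\GL(n+1)\times\GL(n)$]{A Weyl-Type Bound for Rankin--Selberg $L$-functions for $\GL(n+1)\times\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a unitary pure isobaric representation of $\GL(n+1)/\Q$ and $\pi'$ a unitary cuspidal representation of $\GL(n)/\Q$, of any levels and not necessarily tempered. We prove that
\[
L(1/2+it,\pi\times\pi')\ll_{\pi,\pi',\eps}(1+|t|)^{\frac{n(n+1)}{4}\left(1-\frac1{2n+1}\right)+\eps}.
\]
The saving in the exponent exceeds $n/8$, whereas the earlier savings tend to zero with $n$. For $\GL(3)\times\GL(2)$ the exponent is $6/5$. The same bound holds in the spectral aspect of $\pi'$ under uniform parameter growth. The proof uses no amplifier. We shorten the spectral family by lowering the frequency of the test vector, and we bound the geometric side by a sharp count of integral idempotents in a thin tube.
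\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we prove a subconvex bound for Rankin--Selberg $L$-functions on $\GL(n+1)\times\GL(n)$ whose saving grows linearly with the rank. Its exponent extends the Weyl exponent of $\GL(2)\times\GL(1)$ to every $n$.

Let $\pi=\pi_1\boxplus\cdots\boxplus\pi_m$, where the $\pi_j$ are unitary cuspidal representations of general linear groups over $\Q$ whose ranks add up to $n+1$. Let $\pi'$ be a unitary cuspidal representation of $\GL(n)/\Q$. We write $L(s,\pi\times\pi')=\prod_jL(s,\pi_j\times\pi')$ for the $L$-function of \cite{JPSS83}, without its archimedean factor.

\subsection{Subconvexity in the \texorpdfstring{$t$}{t}-Aspect}
The problem is to prove
\begin{equation}\label{delta}
L(1/2+it,\pi\times\pi')\ll_{\pi,\pi',\eps}(1+|t|)^{\frac{(1-\delta)n(n+1)}4+\eps}
\end{equation}
with $\delta$ as large as possible. The value $\delta=0$ is the convexity bound, and $\delta=1$ is the Lindel\"of hypothesis.

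For $n=1$, Good \cite{Goo82} obtained the Weyl value $\delta=1/3$; see \cite{Agg20} for general level. For $n=2$ and full level, Munshi \cite{Mun22} broke the convexity exponent $3/2$, and Lin--Sun \cite{LS21} reached $27/20$, that is, $\delta=1/10$. In general rank, Nelson \cite{Nel21} treated standard $L$-functions, with $\delta\asymp n^{-5}$. Yang \cite[Theorem A]{Yan23} then proved \eqref{delta} with
\[
\delta=\frac1{n(n+1)(3n^2+n-1)},\qquad\text{and with}\quad\delta=\frac1{n(n+1)(3n-1)}\ \text{ for tempered $\pi$}.
\]
Our main result is the following.

\begin{thmx}\label{A}
Let $n\geq2$. For every unitary pure isobaric $\pi$ on $\GL(n+1)/\Q$ and every unitary cuspidal $\pi'$ on $\GL(n)/\Q$, the bound \eqref{delta} holds with $\delta=1/(2n+1)$. Equivalently,
\[
L(1/2+it,\pi\times\pi')\ll_{\pi,\pi',\eps}(1+|t|)^{\frac{n(n+1)}4-\frac{n(n+1)}{4(2n+1)}+\eps}.
\]
\end{thmx}

\begin{remark}
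The saving in the exponent is larger than $n/8$. In \cite{Yan23} it is about $1/(12n^2)$, or about $1/(12n)$ in the tempered case. For $n=2$, Theorem \ref{A} replaces $27/20$ by $6/5$ and allows any level. At $n=1$ the formula gives the Weyl exponent.
\end{remark}

Taking for $\pi$ a sum of copies of one cuspidal representation gives a bound for further pairs of ranks.

\begin{cor}[The case of $\GL(k)\times\GL(n)$]
Let $n\geq2$ and $k\mid n+1$. For unitary cuspidal representations $\pi_0$ of $\GL(k)/\Q$ and $\pi'$ of $\GL(n)/\Q$,
\[
L(1/2+it,\pi_0\times\pi')\ll_{\pi_0,\pi',\eps}(1+|t|)^{\frac{kn}4\left(1-\frac1{2n+1}\right)+\eps}.
\]
\end{cor}

\subsection{Uniform Parameter Growth}
Let $\prod_{j\leq n}\Gamma_\R(s+\lambda_j)$ be the archimedean $L$-factor of $\pi'$. As in \cite{Nel21,Yan23}, uniform parameter growth means that
\begin{equation}\label{growth}
c_\infty T\leq|\lambda_j|\leq C_\infty T,\qquad1\leq j\leq n,
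\end{equation}
where $T\geq1$ and $C_\infty>c_\infty>0$ are fixed. The twist $\pi'\otimes|\det|^{it}$ satisfies this with $T=|t|$ once $|t|$ is large. Thus Theorem \ref{A} is a special case of the next result.

\begin{thmx}\label{B}
Let $n\geq2$ and $M'\geq1$, and fix a unitary pure isobaric representation $\pi$ of $\GL(n+1)/\Q$. If $\pi'$ is a unitary cuspidal representation of $\GL(n)/\Q$ which satisfies \eqref{growth} and has conductor dividing $M'$, then
\[
L(1/2,\pi\times\pi')\ll T^{\frac{n^2(n+1)}{2(2n+1)}+\eps}.
\]
The implied constant depends only on $\pi$, $M'$, $c_\infty$, $C_\infty$ and $\eps$.
\end{thmx}

\begin{remark}
In \cite[Theorem B]{Yan23} it is $\pi$ that varies, in both the spectral and level aspects. That theorem and ours overlap only in the $t$-aspect.
\end{remark}

\subsection{Discussion of the Proofs}
This subsection is informal and is not used later.

\subsubsection{A shorter family}
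The arguments of \cite{Nel23,Nel21,Yan23} use a vector of frequency $T$ in $\pi$, microlocalized in the sense of Nelson--Venkatesh \cite{NV21}. This places $\pi$ in a family of size $T^{n(n+1)/2}$. The second moment over that family recovers convexity, and the whole saving comes from an amplifier.

When $\pi$ is fixed, its coadjoint orbit is essentially the nilpotent cone, which is invariant under scaling. We may therefore use a vector of lower frequency $T/Y$, and the family shrinks to size $(T/Y)^{n(n+1)/2}$. To pair this vector with $\pi'$, we translate it by a unipotent element of size $Y^n$. For $n=1$, this shorter family is the one in Jutila's spectral mean square \cite{Jut04}. The use of translates of vectors in a fixed representation is in the spirit of \cite{BR10,Ven10}.

\subsubsection{The geometric side}
After Cauchy--Schwarz we have about $Y^{n^2}$ integral idempotents of rank one. We must count those lying in a tube of codimension $n$ and width $(T/Y)^{-1/2}$. The expected number is $O(1)$ as long as $Y^{2n+1}\leq T$. We prove this, up to $T^\eps$, at the endpoint and on average against the cusp form on $\GL(n)$.

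The volume bounds of \cite{Nel23,HN23} move a point out of such a tube using the center of $\GL(n)$, and so gain in one direction. We use the whole $n$-dimensional centralizer and gain in all $n$ directions. In suitable coordinates the tube is given by a congruence between polynomials, and the relevant Jacobian is a Bezout matrix. Its degenerations are controlled by an integrability property of the resultant.

\subsubsection{Borrowed ideas}
Two further ingredients come from earlier work. We construct the microlocalized vector in the Kirillov model and use the infinitesimal character to control the remaining directions, following \cite[Part 3]{Nel21}. We control the cusp by Rankin--Selberg unfolding and the inverse transpose, as in \cite{Nel21} and \cite[\S4]{Yan23}. The versions that we need are proved below.

\subsection{Outline of the Paper}
Section \ref{s2} collects the automorphic input, and \S\ref{s3} constructs the test vectors. In \S\ref{s4} we bound the $L$-value by a period, and the period by a count of rational points. The count is carried out in \S\ref{s5}; see Theorem \ref{count}. Theorem \ref{B} is deduced in \S\ref{s6}.

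\subsection{Further Directions}
One would like \eqref{delta} with $\delta$ independent of $n$, and we do not achieve this. For $Y>T^{1/(2n+1)}$ the expected number of points in the tube is a power of $T$. Progress with these test vectors would thus require cancellation between orbital integrals. One would also like to let $\pi'$ be isobaric. The obstacle there is Lemma \ref{first}, which uses cuspidality.

\subsection{Notation}
Put $r=n+1$, $G=\GL(r)$ and $H=\GL(n)$, with $H$ embedded by $h\mapsto\diag(h,1)$. Let $N$, $N_H$ be the upper unipotent subgroups and $P$, $P_H$ the mirabolic subgroups. Gothic letters denote real Lie algebras, and $E_{ij}$ are the matrix units. Let $e$ be the last standard column vector of $\R^r$, let $e^*$ be its transpose, and let $\eta(h)$ be the last row of $h\in H$. For $u\in\R^n$ put
\[
\n(u)=\begin{pmatrix}I_n&u\\&1\end{pmatrix}.
\]
Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. We use the same letter for the associated generic characters of $N$ and $N_H$.

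Put $\Gamma=G(\Z)$, $\Gamma_H=H(\Z)$ and
\[
\mathcal X_\Delta=\{x\in\Gamma_H\backslash H(\R):\ \Delta\leq|\det x|\leq2\Delta\}.
\]
A point $x$ determines the dual lattices $x^{-1}\Z^n$ of columns and $\Z^nx$ of rows. To define the \emph{height} of a lattice, rescale it to covolume one and take the reciprocal length of the shortest nonzero vector in it or in its dual. Let $\hgt(x)$ be the height of $\Z^nx$. We write $\|g\|$ for the larger of the norms of $g$ and $g^{-1}$, $|E|$ for Lebesgue measure, and $\#^*$ for the number of nonzero elements.

Our parameters are
\begin{equation}\label{param}
Y=T^{\frac1{2n+1}},\qquad\kappa=Y^{-n},\qquad F=Y^{n^2(n+1)},\qquad R=Y^{\frac{n(n+1)}2}.
\end{equation}
Thus $\kappa^2T=Y$ and $FR=T^{n(n+1)/2}$, and Theorem \ref{B} asserts the bound $F^{1/2}T^\eps$. By convexity we may assume that $T$ is large. Implied constants may depend on the data listed in Theorem \ref{B}, and $\eps$ may change from line to line.

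In \S\S\ref{s2}--\ref{s5} we assume that $\pi_1,\dots,\pi_m$ are pairwise non-isomorphic. This assumption is removed in \S\ref{s6}.

\section{Automorphic Preliminaries}\label{s2}

\subsection{Whittaker Models}\label{kir}
We identify the smooth vectors of an irreducible generic unitary representation of $\GL(k,\Q_v)$ with their $\psi$-Whittaker functions. We use two facts.
\begin{enumerate}
\item The $L^2$-norm on the mirabolic subgroup, modulo the upper unipotent subgroup, is a $\GL(k,\Q_v)$-invariant norm $\|W\|$ \cite{JS81,Ber84,Bar03}.
\item Every smooth $\psi$-equivariant function on the mirabolic subgroup, compactly supported modulo the unipotent subgroup, is the restriction of a unique $W$ \cite{GK75}, \cite[Proposition 5]{Jac10}.
\end{enumerate}
For $v=\infty$, let $\|W\|_d$ be the sum of the norms of the derivatives of $W$ of order at most $d$.

For a nonzero row $\eta$, choose $h_\eta\in H(\Q_v)$ of determinant one with last row $\eta$. Up to a constant, which we normalize to be $1$ at infinity,
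\begin{equation}\label{haar}
\int_{N_H\backslash H}\Phi(h)|\det h|\,dh=\int_{\Q_v^n}\int_{N_H\backslash P_H}\Phi(ph_\eta)\,dp\,d\eta.
\end{equation}

\subsection{Bounds for \texorpdfstring{$L$}{L}-Functions}
Put $\sigma=\widetilde\pi'$. Fix a nonempty finite set $S$ of primes containing those which divide $M'$ or ramify for $\pi$. Write $L^S(s,\sigma\times\widetilde\sigma)=\sum_lc(l)l^{-s}$, so that $c(l)\geq0$. Li \cite{Li10} proved that this series is $O(T^\eps)$ at $s=1+\eps$. By Cauchy--Schwarz, $L^S(s,\pi\times\pi')\ll T^\eps$ for $\Re s\geq1+\eps$, and the convexity bound holds for all the Rankin--Selberg $L$-functions that occur here. In particular,
\begin{equation}\label{convex}
L^S(s,\pi\times\pi')\ll(FR)^{\max(1-\Re s,\,0)}T^\eps,\qquad\Re s\geq0,\quad|\Im s|\leq T^{1/2}.
\end{equation}
There is no pole in this region. Indeed, a pole at $1+it$ would make $\pi'$ a twist of some $\widetilde\pi_j$ by $|\det|^{-it}$, and then $|t|\gg T$ by \eqref{growth}. We also have
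\begin{equation}\label{dyadic}
\sum_{l\leq x}c(l)\ll T^\eps x,\qquad x>0.
\end{equation}
This follows from Li's bound if $x\leq T^{n^2}$, and otherwise from a shift to $\Re s=1/2$ in a smoothed sum.

\subsection{The Automorphic Form on \texorpdfstring{$G$}{G}}
The representation induced from $\pi_1\otimes\cdots\otimes\pi_m$ is irreducible, and we realize it by Eisenstein series at the origin. This realization has a nonzero Whittaker coefficient, because $L^S(s,\pi_i\times\widetilde\pi_j)$ has no pole at $s=1$ for $i\neq j$ \cite[Chapter 7]{Sha10}.

For $p\notin S$ let $W_p$ be the normalized spherical vector. For $p\in S$ let $K_p$ be the principal congruence subgroup of $H(\Z_p)$ of level $pM'$. Let $W_p$ be the vector whose restriction to $H(\Q_p)$ is supported on $N_HK_p$ and equals $1$ on $K_p$. For $W\in\pi_\infty$, let $\varphi_W$ be the form with Whittaker function $\mathbf W=W\otimes\bigotimes_pW_p$. Then
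\begin{equation}\label{fourier}
\varphi_W(g)=\sum_{\gamma\in N_H(\Q)\backslash H(\Q)}\mathbf W(\gamma g),\qquad g\in P(\A).
\end{equation}
To see this, expand $\varphi_W$ along the columns of $N$ as one does for a cusp form. At a prime $p\in S$, each degenerate term factors through a Bernstein--Zelevinsky derivative of order less than $r$. These derivatives vanish on the $P(\Q_p)$-module $C_c^\infty(N\backslash P,\psi)$ \cite[\S3]{BZ77}, which contains $W_p$.

For $g\in G(\R)$ put $|\varphi|(g)=\max_{k\in G(\widehat\Z)}|\varphi(gk)|$. This is a function on $\Gamma\backslash G(\R)$. We use the same notation on $H$. All our forms have bounded level, so the maximum is comparable to the $L^2$-norm over $k$.

\begin{lemma}\label{L2}
Suppose that $\|W\|\ll1$ and that $\|W\|_d\ll T^{O_d(1)}$ for every $d$. Then $|\varphi_W|(g)\ll(T\|g\|)^{O(1)}$. For each fixed $K$, the integral of $|\varphi_W|^2$ over the image of $\{\|g\|\leq T^K\}$ in $\Gamma\backslash G(\R)$ is $O(T^\eps)$.
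\end{lemma}

\begin{proof}
Write $\varphi_W=E(v,0)$, where $E(v,\lambda)$ is the Eisenstein series of the flat section through $v$, induced from $\bigotimes\pi_j|\det|^{i\lambda_j}$. For $m=1$ it is a twist of a cusp form. We have $\|v\|\asymp\|W\|$.

Near $\lambda=0$ in $\mathbb C^m$, the series is holomorphic and is bounded by a fixed power of $\|g\|$ times a fixed Sobolev norm of $v$ \cite{Lap08,BL24}. This gives the first claim. By Langlands' Plancherel theorem \cite[Chapter VI]{MW95}, for $w\in C_c^\infty(\R^m)$ the function $\int w(\lambda)E(v,\lambda)\,d\lambda$ has norm $O(\|w\|_2\|v\|)$ in $L^2(G(\Q)\backslash G(\A))$.

Fix $w_0\in C_c^\infty(\R^m)$ of integral one whose moments of orders $1,\dots,k-1$ vanish, and put $w(\lambda)=T^{m\eps}w_0(T^\eps\lambda)$. By Taylor's theorem and Cauchy's estimates, the wave packet differs from $\varphi_W$ by $O_k(T^{O_K(1)-k\eps})$ on $\|g\|\leq T^K$. Taking $k$ large proves the second claim.
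\end{proof}

\subsection{The Automorphic Weight on \texorpdfstring{$H$}{H}}
For each prime $p$, let $W_p'$ be the new vector of $\sigma_p$ with $W_p'(1)=1$. Its values on the torus are given by Schur polynomials in the parameters of $L(s,\sigma_p)$ \cite[Theorem 4.1]{Miy14}. These parameters have modulus at most $p^{1/2-1/(n^2+1)}$ \cite{MS04}. Hence $\|W_p'\|\ll1$ for $p\in S$. For $W'\in\sigma_\infty$, let $\varphi'_{W'}$ be the cusp form with Whittaker function $W'\otimes\bigotimes_pW_p'$.

\begin{lemma}\label{first}
For every $W'\in\sigma_\infty$, every $\Delta>0$ and every Borel set $E\subset\R^n$,
\begin{align*}
\int_{\mathcal X_\Delta}|\varphi'_{W'}|^2(x)\,\#^*(\Z^nx\cap E)\,dx&\ll T^\eps\|W'\|^2\Delta^{-1}|E|,\\
\int_{\mathcal X_\Delta}|\varphi'_{W'}|^2(x)\,\#^*(x^{-1}\Z^n\cap E)\,dx&\ll T^\eps\|W'\|^2\Delta|E|.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Phi=\mathbf1_E\otimes\mathbf1_{\widehat\Z^n}$ and $W'_*=W'\otimes\bigotimes_{p\in S}W_p'$. Adelically, the first counting function is $\sum_{v\in\Q^n\smallsetminus0}\Phi(vh)$. By Rankin--Selberg unfolding and the unramified computation \cite{JS81}, the first integral is
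\[
\ll\int|W'_*(h)|^2\Phi(\eta(h))\sum_{l\Delta\leq|\det h|\leq2l\Delta}c(l)\,dh,
\]
where $h$ runs through $N_H\backslash H$ over $\R\times\prod_{p\in S}\Q_p$. The inner sum is $O(T^\eps|\det h|/\Delta)$ by \eqref{dyadic}. By \eqref{haar} and the invariance of the norm, the total is $O(T^\eps\Delta^{-1}|E|\,\|W'_*\|^2)$.

For the second bound, apply this argument to $h\mapsto\varphi'_{W'}({}^th^{-1})$. The quantity $\|W'_*\|^2$ is unchanged, since it is a fixed multiple of the squared Petersson norm divided by the residue of $L^S(s,\sigma\times\widetilde\sigma)$ at $s=1$.
\end{proof}

By Minkowski's theorem, the lemma also gives $\int_{\mathcal X_\Delta}|\varphi'_{W'}|^2\ll T^\eps\|W'\|^2$. Cuspidal functions of fixed level decay rapidly in terms of their Sobolev norms \cite[\S I.2]{MW95}. So for every $K$ there is a $d$ such that
\begin{equation}\label{decay}
|\varphi'_{W'}|(x)\ll T^\eps\hgt(x)^{-K}\|W'\|_d.
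\end{equation}

\section{Construction of Test Vectors}\label{s3}
All groups in this section are real.

\subsection{Quantization}
Let $\tau=\sum_{i\leq n}E_{i+1,i}$. We regard $Z\in\mathfrak g$ as the linear function $\xi\mapsto\tr(Z\xi)$ on $\mathfrak g$. Let $\Op$ be the linear map which sends the polynomial $Z_1\cdots Z_k$ to the symmetrized product of $-i\kappa^2Z_1,\dots,-i\kappa^2Z_k$ in the enveloping algebra. It commutes with conjugation, and it sends real polynomials to symmetric operators. Put
\[
\widetilde Z=-i\kappa Z-\kappa^{-1}\tr(Z\tau).
\]
Then $\Op(Z)=\tr(Z\tau)+\kappa\widetilde Z$ and
\begin{equation}\label{comm}
[\widetilde Z_1,\widetilde Z_2]=-i\tr([Z_1,Z_2]\tau)-i\kappa\widetilde{[Z_1,Z_2]}.
\end{equation}

An operator is \emph{tame} if it is a linear combination, with coefficients $O(1)$, of products of $O(1)$ of the $\widetilde E_{ij}$. It has \emph{order} at most $l$ if each product contains at most $l$ factors with $i=r$. Thus operators of order zero involve only $\mathfrak p$. If $p$ is a polynomial of bounded degree with bounded coefficients, Taylor expansion at $\tau$ gives
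\begin{equation}\label{taylor}
\Op(p)=p(\tau)+\kappa\widetilde{\nabla p(\tau)}+\kappa^2D.
\end{equation}
Here $D$ is tame, and its order is at most the degree of $p$ in the last column of $\xi$.

\subsection{The Test Vector in \texorpdfstring{$\pi_\infty$}{pi}}
Let $\mathbf d=\diag(\theta^n,\dots,\theta,1)$ with $\theta=1/(2\pi\kappa^2)$, so that $\det\mathbf d\asymp F$. Let $\phi$ be a smooth compactly supported function on the space of lower triangular $n\times n$ matrices. By \S\ref{kir} there is a vector $W_\phi\in\pi_\infty$ such that
\[
W_\phi(n_0\mathbf db)=c_T\,\psi(n_0)\,\phi\big((b-1)/\kappa\big)
\]
for $n_0\in N$ and lower triangular $b\in H$, and such that $W_\phi$ vanishes elsewhere on $P$. We choose $c_T=T^{O(1)}$ so that $\|W_\phi\|\asymp\|\phi\|_2$. Such a vector is \emph{localized} if $\phi$ stays in a bounded subset of $C_c^\infty$ as $T$ varies.

\begin{lemma}\label{loc}
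If $W$ is localized and $D$ is tame, then $\|DW\|\ll1$. If $D$ has order zero, then $DW$ is localized. Each of $1,\tau,\dots,\tau^n\in\mathfrak g$ acts on $\pi_\infty$ as a tame operator.
\end{lemma}

\begin{proof}
Let $Z\in\mathfrak p$, and split $bZb^{-1}$ into its strictly upper triangular and lower triangular parts. In the action of $\widetilde Z$ on $\phi$, the first part and the scalar term together give multiplication by $\kappa^{-1}\tr((bZb^{-1}-Z)\tau)$. The second part gives a vector field. Both have bounded derivatives on compact sets in the variable $(b-1)/\kappa$. This proves the second claim.

Write $\det(w-\xi)=w^r-\sum_{k=0}^np_k(\xi)w^{n-k}$. Then $p_k(\tau)=0$ and $\nabla p_k(\tau)=\tau^k$, and $p_k$ has degree at most one in the last column. The operator $\Op(p_k)$ is central, and it acts on the fixed representation $\pi_\infty$ by a scalar $O(\kappa^2)$. So \eqref{taylor} gives
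\begin{equation}\label{casimir}
-i\kappa\tau^k=\widetilde{\tau^k}=\kappa D_k\quad\text{on }\pi_\infty,
\end{equation}
with $D_k$ tame of order at most one. This proves the third claim. Since $\tau^k-E_{r,r-k}\in\mathfrak p$, it also shows that each $\widetilde E_{rj}$ acts as a tame operator of order zero plus $\kappa$ times a tame operator of order at most one.

Let $\mathcal H(l,\mu)$ be the assertion that $\|DW\|\ll\kappa^{-\mu}$ for all localized $W$ and all tame $D$ of order at most $l$. We know $\mathcal H(0,0)$. By the last remark, $\mathcal H(l-1,0)$ and $\mathcal H(l,\mu)$ imply $\mathcal H(l,\max(\mu-1,0))$. It therefore suffices to prove $\mathcal H(l,\mu)$ for some finite $\mu=\mu(l)$.

By \eqref{comm} we may move all factors from $\mathfrak p$ to the right, where they preserve localized vectors. So we need only $\|W\|_l\ll T^{O_l(1)}$ for localized $W$, with an exponent independent of the bounded set containing $\phi$. The restriction of $\pi(\mathbf d)W$ to $P$ is supported in a fixed compact set modulo $N$, because conjugation by $\mathbf d$ contracts lower triangular matrices. Its derivatives of order $k$ are $O(T^{O_k(1)})$. On functions with this fixed support, the extension map of \S\ref{kir} is continuous into the smooth vectors, by the closed graph theorem. The required bound follows.
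\end{proof}

From now on $W=W_\phi$ for one fixed $\phi\neq0$. By Lemma \ref{loc}, the vector $DW$ satisfies the hypotheses of Lemma \ref{L2} whenever $D$ is tame.

\subsection{The Test Vectors in \texorpdfstring{$\sigma_\infty$}{sigma}}

\begin{lemma}\label{planch}
Suppose that the restriction of $W_1\in\pi_\infty$ to $P$ has compact support modulo $N$. For each $u\in\R^n$ there is a smooth vector $\mathcal F_uW_1\in\sigma_\infty$ such that
\[
\langle\mathcal F_uW_1,W'\rangle=\int_{N_H\backslash H}W_1(h\n(-u))\overline{W'(h)}\,dh,\qquad W'\in\sigma_\infty.
\]
Moreover,
\begin{gather}
\sigma(h)\mathcal F_uW_1=\mathcal F_u\,\pi(\n(u)h\n(-u))W_1,\qquad h\in H,\label{equiv}\\
\int_{\R^n}\|\mathcal F_uW_1\|^2du=\int_{N_H\backslash H}|W_1(h)|^2|\det h|^{-1}dh.\label{pl}
\end{gather}
\end{lemma}

\begin{proof}
The Hilbert space of $\sigma_\infty$ is $L^2(N_H\backslash P_H,\psi)$. It contains the functions $W_\eta(p)=W_1(ph_\eta)|\det p|^{-1}$. By \eqref{haar}, the vector
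\[
\mathcal F_uW_1=\int\psi(-\eta u)\,\sigma(h_\eta)^{-1}W_\eta\,d\eta
\]
has the required inner products. Plancherel's theorem in $\eta$ and \eqref{haar} give \eqref{pl}. A change of variable gives \eqref{equiv}, which also shows that the vector is smooth.
\end{proof}

We identify a column $(v_1,\dots,v_r)$ with the polynomial $\sum_kv_{k+1}X^k$, and we write $B_k=[X^k]B$ for the coefficients of a polynomial $B$. Then $\tau$ is multiplication by $X$ modulo $X^{n+1}$, and $e^*B=B_n$. The column $\n(u)e$ is a monic polynomial $A=A^u$ of degree $n$.

\begin{lemma}\label{ball}
There is a ball $\mathcal U\subset\R^n$ of radius $O(1)$ with
\[
\int_{\mathcal U}\|\mathcal F_uW\|^2du\asymp F^{-1}.
\]
For $u\in\mathcal U$ we have $A_k\ll Y^{n-k}$ and $|A_0|\asymp Y^n$.
\end{lemma}

\begin{proof}
Put $p^u(w;\xi)=e^*\adj(w-\xi)\n(u)e$. This is the characteristic polynomial of the upper left $n\times n$ block of $\n(-u)\xi\n(u)$. It is affine in $u$, it does not involve the last column of $\xi$, and $p^u(w;\tau)=A^u(w)$.

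The operator $\Op(p^0(w;\cdot))$ is central for $H$, and it acts on $\sigma_\infty$ by a real monic polynomial $A^\circ(w)$. By \eqref{equiv},
\begin{equation}\label{cent}
\mathcal F_u\Op(p^u(w;\cdot))W_1=A^\circ(w)\,\mathcal F_uW_1.
\end{equation}
Let $(\mu_j)$ be the infinitesimal character of $\sigma_\infty$. The classification of generic unitary representations gives $|\mu_j|=|\lambda_j|+O(1)$ after reordering. By the Harish-Chandra isomorphism, $|A^\circ_{n-k}|=\kappa^{2k}(|e_k(\mu)|+O(T^{k-1}))$, where $e_k$ is the elementary symmetric function. Hence $A^\circ_k\ll Y^{n-k}$ and $|A^\circ_0|\asymp Y^n$. Write $A^\circ=A^{u_0}$, and note that $|u_0|\asymp\kappa^{-1}$.

Comparing \eqref{cent} with \eqref{taylor} gives
\[
|u-u_0|\,\|\mathcal F_uW\|\ll\kappa(1+|u|)\sum_D\|\mathcal F_uDW\|,
\]
for finitely many tame $D$ of order zero which do not depend on $u$. By \eqref{pl}, the integral of $\|\mathcal F_uW\|^2$ over $|u-u_0|>K$ is therefore $O((\kappa+K^{-1})^2F^{-1})$. The integral over $\R^n$ is $\asymp F^{-1}$. So we may take for $\mathcal U$ the ball about $u_0$ whose radius is a large constant $K$.
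\end{proof}

Let $u\in\mathcal U$. Put $\alpha=A/A_0$, so that
\begin{equation}\label{alpha}
\alpha_0=1,\qquad\alpha_k\ll Y^{-k},\qquad|\alpha_n|\asymp Y^{-n}.
\end{equation}
Define $f\in\mathfrak g$ by
\begin{equation}\label{f}
fB=(B-B_0\alpha)/X.
\end{equation}
Then $f=O(1)$, $fA=0$ and $e^*f=0$. Hence $f_H=\n(-u)f\n(u)$ lies in $\mathfrak h$. It is the upper left block of $f$, so it is also $O(1)$.

\begin{lemma}\label{flow}
There are real numbers $\chi_j$ and tame operators $D_j'$ of order zero, depending on $u\in\mathcal U$, such that
\[
(\sigma(f_H^j)-i\chi_j)\,\mathcal F_uW_1=\mathcal F_uD_j'W_1,\qquad1\leq j\leq n,
\]
for every $W_1$ as in Lemma \ref{planch}.
\end{lemma}

\begin{proof}
Identify $\n(u)\mathfrak h\n(-u)$ with the endomorphisms of $\R[X]/(A)$. The compression of $\tau$ to this space is multiplication by $X$, and its inverse is $f$. So, as power series in $w$,
\[
\nabla p^u(w;\tau)=-A(w)(w-f^{-1})^{-1}=A(w)\sum_{j\geq1}w^{j-1}f^j.
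\]
Let $q_j(\xi)$ be the coefficient of $w^{j-1}$ in
\[
p^u(w;\xi)/A(w)=\alpha(w)^{-1}e^*\adj(w-\xi)\alpha.
\]
It is real, it has bounded coefficients, and $\nabla q_j(\tau)=f^j$. By \eqref{taylor}, $\Op(q_j)$ is a real constant plus $\kappa^2(-if^j+D)$, with $D$ tame of order zero. By \eqref{cent}, $\mathcal F_u\Op(q_j)$ is a real multiple of $\mathcal F_u$. Now divide by $\kappa^2$ and use \eqref{equiv}.
\end{proof}

We set $W'_u=\mathcal F_uW$ and $\mathcal N(u)=\sum_D\|\mathcal F_uDW\|$. Here $D$ runs over the products of at most $d_0$ of the $\widetilde E_{ij}$ with $i\leq n$, and $d_0$ is a large constant. By Lemma \ref{loc} and \eqref{pl},
\begin{equation}\label{N}
\int_{\mathcal U}\mathcal N(u)\,du\ll F^{-1/2}.
\end{equation}

\section{The Period Integral}\label{s4}
Fix a smooth function $V$ supported in $[1,2]$. Put $\widehat V(s)=\int V(y)y^{-s-1}dy$, and suppose that $\widehat V(0)=1$. For $u\in\mathcal U$ and $\Delta>0$, define
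\[
I(u,\Delta)=\int_{H(\Q)\backslash H(\A)}\varphi_W(h\n(-u))\,\overline{\varphi'_{W'_u}(h)}\,V\Big(\frac{|\det h|}\Delta\Big)\,dh,
\]
with $\n(-u)$ placed at infinity.

\subsection{The Spectral Side}

\begin{prop}\label{spec}
We have
\[
L^S(1/2,\pi\times\pi')\ll T^\eps\Big(F^{1/2}+F\sup_{R^{-2}\leq\Delta\leq1}\int_{\mathcal U}|I(u,\Delta)|\,du\Big).
\]
\end{prop}

\begin{proof}
Insert \eqref{fourier} and unfold. This is justified because $\mathbf W(h)V(|\det h|/\Delta)$ has compact support modulo $N_H(\A)$. The local integrals at $p\in S$ are positive constants, and those at $p\notin S$ are the local $L$-factors. Mellin inversion gives
\[
\int_{\mathcal U}I(u,\Delta)\,du=\frac c{2\pi i}\int_{(1)}L^S(1/2+s,\pi\times\pi')\,z(s)\widehat V(s)\Delta^{-s}ds,
\]
where $c\asymp1$ and $z(s)=\int_{\mathcal U}\langle\mathcal F_uW^{(s)},\mathcal F_uW\rangle\,du$. Here $W^{(s)}$ is the vector whose restriction to $P$ is $|\det|^sW$. We have $z(s)\ll F^{\Re s-1}$ by \eqref{pl}, and $z(0)\asymp F^{-1}$ by Lemma \ref{ball}.

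Integrate against $d\Delta/\Delta$ over $[R^{-2},1]$. This replaces $\Delta^{-s}$ by $(R^{2s}-1)/s$. In the term with $-1/s$, move to $\Re s=1/2+\eps$; the result is $O(F^{-1/2}T^\eps)$. In the term with $R^{2s}/s$, the range $|\Im s|>T^{1/2}$ is negligible, and we move the rest to $\Re s=-1/2$. By \eqref{convex}, the new integral is
\[
\ll T^\eps\cdot FR\cdot F^{-3/2}\cdot R^{-1}=F^{-1/2}T^\eps.
\]
The residue at $s=0$ is $c\,z(0)L^S(1/2,\pi\times\pi')$, and the proposition follows.
\end{proof}

\subsection{Reduction to a Counting Problem}\label{coords}
Fix $u\in\mathcal U$. For $x\in\Gamma_H\backslash H(\R)$, let
\[
\mathcal L_x=\{(\beta,a,\beta',a'):\ \beta\in x^{-1}\Z^n,\ \ \beta'\in\Z^nx,\ \ a,a'\in\Z,\ \ \beta'\beta+aa'=1\}.
\]
We describe real quadruples by pairs $(B,C)$ of polynomials of degree at most $n$, defined by
\[
B=A_0^{-1}\n(u)\binom\beta a,\qquad(\beta',a')\,\n(-u)v=[X^n]\frac{vC}\alpha\quad\text{for all }v\in\R^r.
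\]
These are linear coordinates. Increasing $a$ by one adds $\alpha$ to $B$, and increasing $a'$ by one adds $\alpha$ to $C$. Moreover,
\begin{equation}\label{jac}
B_n=a\alpha_n,\qquad C_n=a'\alpha_n,\qquad d\beta\,da=|A_0|^{n+1}dB,\qquad d\beta'\,da'=dC.
\end{equation}
The \emph{tube} is the set
\begin{equation}\label{tube}
\mathcal T=\{(B,C):\ B,C=O(1),\quad BC\equiv\alpha^2+O(\kappa)\bmod X^{n+1}\},
\end{equation}
with suitable fixed constants. On it, $|B_0|\asymp|C_0|\asymp1$.

For $s\in\R^n$, put $f_s=\sum_js_jf^j$ and $h_s=\exp(\sum_js_jf_H^j)$. The operator $f$ is self-adjoint for the pairing $[X^n]BC/\alpha$, because $[X^n](fB)C/\alpha=[X^{n+1}]BC/\alpha$. Hence $\mathcal L_{xh_s}$ is the image of $\mathcal L_x$ under the flow
\begin{equation}\label{action}
s\cdot(B,C)=(e^{-f_s}B,\ e^{f_s}C).
\end{equation}

\begin{defn}
A \emph{regular weight} is a function $\Omega\geq0$ on $\Gamma_H\backslash H(\R)$ which is invariant under the center, is supported where $\hgt(x)\leq T^{O(1)}$, and satisfies
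\begin{equation}\label{reg}
\int_{\mathcal X_\Delta}\Omega\,\#^*(x^{-1}\Z^n\cap E)\,dx\ll\Delta|E|,\qquad\int_{\mathcal X_\Delta}\Omega\,\#^*(\Z^nx\cap E)\,dx\ll\frac{|E|}\Delta
\end{equation}
for all $\Delta>0$ and all Borel sets $E$. We put $\Omega_c(x)=\int_{[-c,c]^n}\Omega(xh_s)\,ds$.
\end{defn}

If $\Omega$ is regular, then $\int_{\mathcal X_\Delta}\Omega\ll1$ by Minkowski's theorem, and $\Omega_1$ and $\Omega_2$ are regular.

\begin{prop}\label{geo}
For each $u\in\mathcal U$ there is a regular weight $\Omega$, with constants independent of $u$, such that
\[
|I(u,\Delta)|^2\ll T^\eps\mathcal N(u)^2\Big(1+\int_{\mathcal X_\Delta}\Omega_1(x)\,\#(\mathcal L_x\cap\mathcal T)\,dx\Big),\qquad R^{-2}\leq\Delta\leq1.
\]
\end{prop}

\begin{proof}
We use the following inequality twice. For a smooth function $\Phi$ on a Lie group, elements $Z_1,\dots,Z_k$ of the Lie algebra and real numbers $\chi_1,\dots,\chi_k$,
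\begin{equation}\label{sob}
|\Phi(g)|\leq\sum_{\mathcal I\subset\{1,\dots,k\}}\int_{[0,1]^k}\big|(D_{\mathcal I}\Phi)(ge^{s_1Z_1}\cdots e^{s_kZ_k})\big|\,ds.
\end{equation}
Here $D_{\mathcal I}$ is the product of the $Z_j-i\chi_j$ with $j\in\mathcal I$, in decreasing order of $j$. The case $k=1$ is the fundamental theorem of calculus, and the general case follows by iteration.

\emph{Step 1: truncation.} By \eqref{equiv}, $\|W'_u\|_d\ll T^{O_d(1)}\mathcal N(u)$ for $d\leq d_0$. By Lemma \ref{L2} and \eqref{decay}, the range $\hgt(x)>T^K$ contributes $O(\mathcal N(u))$ to $I(u,\Delta)$ if $K$ is a large constant. Let $\Theta$ be the restriction of $|\varphi'_{W'_u}|$ to the rest of $\mathcal X_\Delta$. It remains to bound
\[
I_0=\int\Theta(x)\,|\varphi_W|(x\n(-u))\,dx.
\]

\emph{Step 2: thickening.} Apply \eqref{sob} to $\varphi_W$. We take first the $r^2$ elements $\kappa E_{ij}$, with $\chi=\kappa^{-1}\tr(E_{ij}\tau)$, and then $1,\tau,\dots,\tau^n$, with $\chi=0$. By Lemma \ref{loc}, every $D_{\mathcal I}$ acts as a tame operator. We get
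\[
|\varphi_W|(g)\leq\int\omega(j)\Phi(gj)\,dj,\qquad\Phi=\sum_{\mathcal I}|\varphi_{D_{\mathcal I}W}|,
\]
where $\omega$ is a probability density supported on a set of the form
\[
J=\{j\in G(\R):\ \|j\|\ll1,\quad j\tau-\tau j=O(\kappa)\}.
\]
Such sets are closed under products and inverses, up to the constants. The product of the first $r^2$ exponentials is $1+O(\kappa)$ and has density $O(\kappa^{-r^2})$. The product of the others lies in a given ball of radius $O(\kappa)$ with probability $O(\kappa^r)$. Hence $\omega\ll\kappa^{-n(n+1)}$.

\emph{Step 3: Cauchy--Schwarz.} We now have $I_0\leq\int_{\Gamma\backslash G(\R)}\Phi\,\mathcal P$, where
\[
\mathcal P(g)=\int\Theta(x)\sum_{\gamma\in\Gamma}\omega(\n(u)x^{-1}\gamma g)\,dx.
\]
This function is supported on the image of $\{\|g\|\leq T^{O(1)}\}$. So $I_0^2\ll T^\eps\|\mathcal P\|_2^2$ by Lemma \ref{L2}. Put $\omega_2(g)=\int\omega(gj)\omega(j)\,dj$. Expanding the square and using $2\Theta(x)\Theta(y)\leq\Theta(x)^2+\Theta(y)^2$, we obtain
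\[
\|\mathcal P\|_2^2\leq\int\Theta(x)^2\sum_{\gamma\in\Gamma/\Gamma_H}\int_{H(\R)}\omega_2\big(\n(u)x^{-1}\gamma y\,\n(-u)\big)\,dy\,dx.
\]

\emph{Step 4: the orbital integrals.} Suppose that $y_1$ and $y_2$ both contribute to the inner integral, and put $h=y_1^{-1}y_2$. Then $j=\n(u)h\n(-u)$ lies in $J$ and fixes $e^*$. Hence $e^*\tau^kj=e^*\tau^k+O(\kappa)$ for all $k$, so $j=1+O(\kappa)$. This says that $h-1$ and $(h-1)u$ are $O(\kappa)$. Since $|u|\asymp\kappa^{-1}$, such $h$ have measure $O(\kappa^{n^2+n})$. The inner integral is therefore $O(1)$.

The coset $\gamma\Gamma_H$ is determined by the point of $\mathcal L_x$ formed from the column $x^{-1}\gamma e$ and the row $e^*\gamma^{-1}x$. Suppose that $j=\n(u)x^{-1}\gamma y\n(-u)\in J$, and let $z$ be the first column of $j$. Then $j=z(\tau)+O(\kappa)$, and so $|z_0|\asymp1$. It follows that $B\equiv z\alpha+O(\kappa)$ and $C\equiv z^{-1}\alpha+O(\kappa)$ modulo $X^{n+1}$. Thus the point lies in $\mathcal T$, and
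\[
\|\mathcal P\|_2^2\ll\int\Theta(x)^2\,\#(\mathcal L_x\cap\mathcal T)\,dx.
\]

\emph{Step 5: the weight.} Apply \eqref{sob} to $\varphi'_{W'_u}$, with $Z_j=f_H^j$ and the numbers $\chi_j$ of Lemma \ref{flow}. By that lemma, $\|D_{\mathcal I}W'_u\|\ll\mathcal N(u)$. We may assume $\mathcal N(u)\neq0$. By Lemma \ref{first},
\[
\Omega=T^{-\eps}\mathcal N(u)^{-2}\,\mathbf1_{\hgt\leq T^{K+1}}\sum_{\mathcal I}|\varphi'_{D_{\mathcal I}W'_u}|^2
\]
is a regular weight. Finally, $\Theta^2\ll T^\eps\mathcal N(u)^2\Omega_1$ by \eqref{sob} and Cauchy--Schwarz.
\end{proof}

\section{Geometric Side: Counting Rational Points}\label{s5}
This section proves the following estimate.

\begin{thm}\label{count}
Let $u\in\mathcal U$, let $\Omega$ be a regular weight, and let $R^{-2}\leq\Delta\leq1$. Then
\[
\int_{\mathcal X_\Delta}\Omega_1(x)\,\#(\mathcal L_x\cap\mathcal T)\,dx\ll T^\eps.
\]
\end{thm}

Below, integrals over $x$ are taken over $|\det x|\asymp\Delta$. We shall enlarge the constants in this range a bounded number of times.

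\subsection{Lattice Points in Pairs of Ellipsoids}

\begin{lemma}\label{pair}
Let $\Omega$ be regular. Let $E$ and $E'$ be ellipsoids with arbitrary centers, with axes of length between $T^{-O(1)}$ and $T^{O(1)}$, and with $|E||E'|\gg1$. Then
\[
\int\Omega(x)\,\#^*(x^{-1}\Z^n\cap E)\,\#^*(\Z^nx\cap E')\,dx\ll T^\eps|E||E'|.
\]
\end{lemma}

\begin{proof}
Call the two counts $\mathsf N$ and $\mathsf N'$, and put $v=\Delta|E|$ and $v'=|E'|/\Delta$. Choose $g\in\mathrm{SL}(n,\R)$ taking $E$ to a ball, and let $t=t(x)$ be the height of $gx^{-1}\Z^n$. By both parts of \eqref{reg}, $\int_{t>\lambda}\Omega\ll\lambda^{-n}$. Since $t\leq T^{O(1)}$ on the support of $\Omega$, we get $\int\Omega\,t^n\ll\log T$.

Rescale this lattice to covolume one. The ball then has radius $\asymp v^{1/n}$. The successive minima $m_i$ satisfy $t^{-1}\ll m_i\ll t$ and $\prod m_i\asymp1$. Therefore
\[
\mathsf N\ll\sum_{j=0}^n\frac{v^{j/n}}{m_1\cdots m_j}\ll\sum_{j=0}^nv^{j/n}t^{\min(j,n-j)}\ll1+v+(vt^n)^{1/2}.
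\]
As $\mathsf N$ is an integer, $\mathsf N^2\ll\mathsf N+v^2+vt^n$. Since $\int\Omega\,\mathsf N\ll v$, we obtain $\int\Omega\,\mathsf N^2\ll(v+v^2)\log T$.

The same estimates hold for $\mathsf N'$, with a height $t'$. By symmetry assume $v'\geq v$, so that $v'\gg1$ and $\mathsf N'\ll v'+(v't'^n)^{1/2}$. By Cauchy--Schwarz,
\[
\int\Omega\,\mathsf N\mathsf N'\ll vv'+\big((v+v^2)v'\big)^{1/2}\log T\ll vv'\log T.\qedhere
\]
\end{proof}

\subsection{The Bezout Matrix}
In this subsection $\alpha$ is any polynomial of degree at most $n$ with bounded coefficients and $\alpha_0=1$, and $f$ is given by \eqref{f}. Define
\[
\mathcal B(B,C)=\Big([X^{k-1}]\,\frac{B\,f^jC-C\,f^jB}\alpha\Big)_{1\leq k,j\leq n}.
\]
This is the Jacobian matrix of the first $n$ coefficients of $BC/\alpha$ along the flow \eqref{action}. Let $\nu_1\geq\cdots\geq\nu_n$ be its singular values, and put $\nu_{n+1}=0$.

If $B_0=C_0=1$, then $B^*(w)=w^nB(1/w)$ and $C^*(w)=w^nC(1/w)$ are monic of degree $n$. We write $\Res(B,C)$ for their resultant.

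\begin{lemma}\label{bezout}
Let $B$ and $C$ have bounded coefficients, with $B_0=C_0=1$. Then $\det\mathcal B=\pm\Res(B,C)$. Moreover, there is a constant $c_1>0$ with the following property. If $\nu_{d+1}\leq c_1\nu_d$, then the upper left $d\times d$ minor of $\mathcal B$ has modulus at least $c_1\nu_1\cdots\nu_d$.
\end{lemma}

\begin{proof}
The operator $f$ acts on the power series $B/\alpha$ as the backward shift. Writing $[\,\cdot\,]_{<j}$ for truncation, we get
\[
\frac{B\,f^jC-C\,f^jB}\alpha=X^{-j}\big(C\,[B/\alpha]_{<j}-B\,[C/\alpha]_{<j}\big).
\]
This is a polynomial of degree less than $n$. Its reversal in degree $n-1$ is congruent modulo $B^*$ to $C^*$ times a monic polynomial of degree $j-1$. Let $\mathcal M$ be multiplication by $C^*$ on $\R[w]/(B^*)$. Then $\mathcal B$ is obtained from the matrix of $\mathcal M$ by reversing the rows and multiplying on the right by a bounded upper unitriangular matrix.

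This gives the determinant, and it shows that $\mathcal B$ and $\mathcal M$ have comparable singular values. Let $\mathcal V_d$ be the space of polynomials of degree less than $d$. Up to sign, the minor in question is the determinant of the map $\mathcal V_d\to\mathcal V_n/\mathcal V_{n-d}$ induced by $\mathcal M$.

Suppose that the second claim fails, and now let $\nu_i$ denote the singular values of $\mathcal M$. Along some sequence of data, both $\nu_{d+1}/\nu_d$ and the minor divided by $\nu_1\cdots\nu_d$ tend to zero. Pass to a subsequence on which $B^*$ and the singular vectors converge. Let $\mathcal K$ be the limit of the span of the last $n-d$ right singular vectors, and let $\mathcal K'$ be the limit of the span of the first $d$ left singular vectors.

For a unit vector $v$ in the former span, $|\mathcal Mwv|=|w\mathcal Mv|\ll\nu_{d+1}$. So $wv$ is within $O(\nu_{d+1}/\nu_d)$ of that span. Hence $\mathcal K$ is an ideal of the limit ring. The transposed argument shows that $\mathcal K'$ is an ideal.

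An ideal of codimension $k$ is generated by a monic divisor of $B^*$ of degree $k$, so it is complementary to $\mathcal V_k$. Thus $\mathcal K\oplus\mathcal V_d=\mathcal K'\oplus\mathcal V_{n-d}=\mathcal V_n$. But $\wedge^d\mathcal M/(\nu_1\cdots\nu_d)$ converges to $\wedge^d$ of a map with kernel $\mathcal K$ and image $\mathcal K'$. The corresponding minor of that map is nonzero, which is a contradiction.
\end{proof}

\begin{lemma}\label{integ}
Let $0<\vartheta<1$. Let $\Sigma'$ be a compact set of polynomials $B$ of degree at most $n$ with $B_0=1$, and suppose that $1\notin\Sigma'$. Define $C$ by $BC\equiv\alpha^2\bmod X^{n+1}$. Then, uniformly for $\alpha$ in a neighborhood of $1$,
\[
\int_{\Sigma'}|\Res(B,C)|^{-\vartheta}\big(|B_n|^{-\vartheta}+|C_n|^{-\vartheta}\big)\,dB\ll1.
\]
\end{lemma}

\begin{proof}
We treat $g=B_n\Res(B,C)$; the argument for $C_n$ is the same. Let $w_i$ and $w_i'$ be the roots of $B^*$ and $C^*$.

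First, $|g|^{-\vartheta}$ is locally integrable on the space $\R^{2n}$ of all pairs with $B_0=C_0=1$. Indeed, $|g|=\prod_i|w_iC^*(w_i)|$. Use as coordinates the $w_i$ and the values $C^*(w_i)$, taking one from each conjugate pair. The two Vandermonde Jacobians cancel. It remains to note that $|x|^{-\vartheta}$ is locally integrable on $\R$, and $|x|^{-2\vartheta}$ on $\mathbb C$.

Next we pass to a slice. Let $p_k$ be the $k$-th power sum of all $2n$ roots, and put $\mathbf p=(p_1,\dots,p_n)$. Since $\log(BC)=-\sum_kp_kX^k/k$, the pair $(B,\mathbf p)$ is a global coordinate system. The congruence $BC\equiv\alpha^2$ fixes $\mathbf p$, and $\alpha=1$ corresponds to $\mathbf p=0$. For $l\geq0$, the derivation
\[
L_l=\sum_i\big(w_i^{l+1}\partial_{w_i}+w_i'^{\,l+1}\partial_{w_i'}\big)
\]
defines a real polynomial vector field on $\R^{2n}$. We have $L_lp_k=kp_{k+l}$. Also $L_lg$ is a polynomial multiple of $g$, since $L_l$ maps each of $w_i$ and $w_i-w_j'$ to a multiple of itself. So the local flows of the $L_l$ change $|g|$ by bounded factors.

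Consider a point with $\mathbf p=0$ and $B\neq1$. It has a nonzero root. By the Vandermonde determinant, it then has more than $n$ distinct nonzero roots. We claim that the vectors $L_l\mathbf p$ span $\R^n$ at this point. Otherwise $\sum_{k\leq n}c_kp_{k+l}=0$ for all $l\geq0$, with the $c_k$ not all zero. The polynomial $\sum c_kw^k$ would then vanish at every root, which is impossible.

Choose $n$ of the fields for which the $L_l\mathbf p$ are independent. By the implicit function theorem, their flows carry the slice $\mathbf p=0$, near our point, to every nearby slice. In the coordinate $B$, these maps are $C^1$-close to the identity. Hence there are bounded neighborhoods $O_1\subset O_2\subset O_3$ of $B$ such that
\[
\int_{O_1}|g(B,\mathbf p)|^{-\vartheta}dB\ll\int_{O_2}|g(B,0)|^{-\vartheta}dB\ll\int_{O_3}|g(B,\mathbf p')|^{-\vartheta}dB
\]
for all small $\mathbf p$ and $\mathbf p'$. The average of the right side over $\mathbf p'$ is finite by the first step. The lemma now follows from the compactness of $\Sigma'$.
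\end{proof}

\subsection{Decomposition of the Tube}\label{decomp}
We return to the polynomial $\alpha$ of \eqref{alpha}.

\subsubsection{The degenerate points}
If $\beta=0$ or $\beta'=0$, then $a=a'=\pm1$. The points with $\beta=\beta'=0$ contribute $O(1)$ to Theorem \ref{count}.

If $\beta=0$, then $B=\pm\alpha$, and so $C=\pm\alpha+O(\kappa)$ on $\mathcal T$. By \eqref{jac}, $\beta'$ lies in a set of measure $O(\kappa^n|A_0|^{-1})=O(R^{-2})$. If $\beta'=0$, then $B=\pm\alpha+O(\kappa)$, and so $\beta=O(1)$. By \eqref{reg}, the degenerate points contribute in total
\[
\ll1+R^{-2}\Delta^{-1}+\Delta\ll1.
\]

Let $\mathcal L_x^*$ be the set of the remaining points of $\mathcal L_x$. For a set $\mathcal E$ of pairs, put
\[
\mathfrak m_\Omega(\mathcal E)=\int\Omega(x)\,\#(\mathcal L_x^*\cap\mathcal E)\,dx.
\]
We must show that $\mathfrak m_{\Omega_1}(\mathcal T)\ll T^\eps$.

\subsubsection{Rescaling}
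Put $\langle B\rangle=\max_{k\geq1}|B_k/B_0|^{1/k}$, and let $K$ be a large constant, depending on $\eps$. We divide $\mathcal T$ into the \emph{core} $\langle B\rangle\leq y$, where $y=K/Y$, and $O(\log T)$ \emph{shells} $y/2<\langle B\rangle\leq y$, where $K/Y\leq y\ll1$.

Fix one piece and put
\[
\rho=(yY)^{-n/2},\qquad\text{so that}\quad\kappa=\rho^2y^n.
\]
From now on we replace $B(X)$, $C(X)$, $\alpha(X)$ by $B(X/y)$, $C(X/y)$, $\alpha(X/y)$, keeping the same letters. We define $f$ from the new $\alpha$ by \eqref{f}. The flow keeps the form \eqref{action}, with $s_j$ replaced by $y^js_j$. Increasing $a$ or $a'$ by one still adds $\alpha$ to $B$ or $C$. By \eqref{alpha} and \eqref{jac},
\begin{equation}\label{scaled}
\begin{gathered}
\alpha=1+O(K^{-1}),\qquad|B_n|\asymp\rho^2|a|,\qquad|C_n|\asymp\rho^2|a'|,\\
d\beta\,da\,d\beta'\,da'\asymp\rho^{-2(n+1)}\,dB\,dC.
\end{gathered}
\end{equation}
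On our piece of the tube, $B$ is bounded and
\begin{equation}\label{thin}
[X^k](BC/\alpha-\alpha)\ll\rho^2y^{n-k},\qquad0\leq k\leq n.
\end{equation}
In particular $C$ is bounded.

In the core we have $\rho\asymp_K1$. There $(\beta,\beta')$ lies in a product of two ellipsoids of total volume $O_K(1)$, and $a,a'\ll_K1$. By Lemma \ref{pair}, the core contributes $O(T^\eps)$.

\subsubsection{Cells}
Now consider a shell. Let $\Sigma=\{B:B_0=1,\ 1/2\leq\langle B\rangle\leq1\}$. For $\hat B\in\Sigma$, define $\hat C$ by $\hat B\hat C\equiv\alpha^2\bmod X^{n+1}$. A \emph{cell} about $\hat B$ is a set of the form
\[
\mathcal Q=\big\{\big(\mu\hat B+O(\rho),\ \mu^{-1}\hat C+O(\rho)\big):\ |\mu|\asymp1\big\},
\]
with constants independent of $K$. By \eqref{thin}, the shell is covered by the cells about a maximal $\rho$-separated subset of $\Sigma$.

\subsection{The Mass of a Cell}

\begin{lemma}\label{cell}
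For every regular weight $\Omega$ and every cell $\mathcal Q$ about $\hat B$,
\[
\mathfrak m_\Omega(\mathcal Q)\ll T^\eps\Big(\frac1{|\hat B_n|+\rho}+\frac1{|\hat C_n|+\rho}\Big).
\]
\end{lemma}

\begin{proof}
We first compute some volumes. Take a ball of radius $\asymp\rho$ in $B$ and another in $C$. By \eqref{scaled}, their product has volume $\asymp1$ in the coordinates $(\beta,a,\beta',a')$. The longest chord of the first ball in the direction of $a$ has length $\asymp\rho$, while $a$ ranges over an interval of length $\asymp\rho^{-1}$ on that ball. The same holds for $a'$ and the second ball. This has two consequences.
\begin{enumerate}
\item[(i)] The part of the product where $a=0$ projects to a set of $(\beta,\beta')$ of volume $O(1)$.
\item[(ii)] For $M\geq1$, the part where $|a|\ll M$ projects to a set of volume $O(\rho^{-2}\min(1,M\rho))$.
\end{enumerate}
Each projection is a product of two convex sets. By John's theorem, we can enclose it in a product of ellipsoids whose volume has the stated order. Both orders are $\gg1$, so Lemma \ref{pair} applies.

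Consider the points of $\mathcal Q$ with $a=0$. They exist only if $\hat B_n\ll\rho$. The cell is covered by $O(\rho^{-1})$ products of balls. Since $C_0\ll1$, the vector $\beta'$ determines $a'$ up to $O(1)$ choices. By (i), these points contribute $O(T^\eps\rho^{-1})$, which is acceptable. The points with $a'=0$ are treated in the same way.

Now consider the points with $a'\neq0$ and $M\leq|a|<2M$, for one of $O(\log T)$ values $M\geq1$. They exist only if $\hat B_n\ll M\rho^2+\rho$. Since $\Omega$ is invariant under the center, we may count each point of $\mathcal L_x^*$ with the weight
\[
\big|\{\lambda\in[1,2]:\ (\lambda\beta,a,\lambda^{-1}\beta',a')\in\mathcal Q\}\big|.
\]

To bound this weight, choose $k\geq1$ with $|\hat B_k|\gg1$, and put $\ell(B)=B_0-B_k/\hat B_k$. Then $\ell\ll\rho$ on $\mathcal Q$, and $\ell(\alpha)\geq1/2$ because $K$ is large. The condition on $\lambda$ therefore implies $a\ell(\alpha)+\lambda b\ll\rho$, where $b$ depends only on $\beta$. As $\rho$ is small, this forces $|b|\gg M$. So the weight is $O(\rho/M)$.

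If the weight is nonzero, then $(\beta,a/\lambda,\beta',\lambda a')$ lies in a larger cell about $\hat B$. Thus $(\beta,\beta')$ lies in one of $O(\rho^{-1})$ sets of type (ii). It determines the nonzero integer $aa'=1-\beta'\beta\ll\rho^{-4}$, and hence it determines $(a,a')$ up to $O(T^\eps)$ choices. By Lemma \ref{pair}, these points contribute
\[
\ll T^\eps\cdot\frac\rho M\cdot\frac1\rho\cdot\frac{\min(1,M\rho)}{\rho^2}\ll\frac{T^\eps}{M\rho^2+\rho}\ll\frac{T^\eps}{|\hat B_n|+\rho}.\qedhere
\]
\end{proof}

\subsection{Transversality}

\begin{lemma}\label{trans}
Let $\mathcal Q$ be a cell about $\hat B$, and let $\nu_i$ be the singular values of $\mathcal B(\hat B,\hat C)$. There is a larger cell $\mathcal Q^+$ about $\hat B$ such that
\[
\mathfrak m_{\Omega_1}(\mathcal T\cap\mathcal Q)\ll\mathfrak m_{\Omega_2}(\mathcal Q^+)\prod_{i=1}^n\frac\rho{\nu_i+\rho}.
\]
\end{lemma}

\begin{proof}
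Let $K_1$ be a large constant. Let $d$ be the largest index with $\nu_d\geq K_1\rho$ and $\nu_{d+1}\leq c_1\nu_d$, and put $d=0$ if there is none. Since $\nu_{n+1}=0$, the maximality of $d$ gives $\nu_{d+1}\ll\rho$. If $d=0$ there is nothing to prove, so assume $d\geq1$.

Choose $s$ uniformly at random from the box
\[
|s_j|\leq\rho y^j\quad(j\leq d),\qquad s_j=0\quad(j>d).
\]
Before rescaling, these parameters have size at most $\rho\leq1$. The corresponding elements $h\in H(\R)$ thus satisfy $\Omega_1(xh)\leq\Omega_2(x)$. Changing variables gives
\[
\mathfrak m_{\Omega_1}(\mathcal T\cap\mathcal Q)\leq\int\Omega_2(x)\sum_{q\in\mathcal L_x^*}\operatorname{Prob}(s\cdot q\in\mathcal T\cap\mathcal Q)\,dx.
\]
If the probability is nonzero, then $s\cdot q$ lies in a larger cell $\mathcal Q^+$ for every $s$ in the box. In particular $q\in\mathcal Q^+$.

Fix such a point $q$. Consider the map which sends $s$ to the first $d$ coefficients of $BC/\alpha$ at $s\cdot q$. Since $\mathcal B$ is bilinear, the Jacobian matrix of this map is $\mathcal B_d+O(\rho)$, where $\mathcal B_d$ is the upper left $d\times d$ block of $\mathcal B(\hat B,\hat C)$. By Lemma \ref{bezout}, $|\det\mathcal B_d|\gg\nu_1\cdots\nu_d$. Cramer's rule then gives $\mathcal B_d^{-1}\ll\nu_d^{-1}\leq(K_1\rho)^{-1}$.

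If $K_1$ is large, the map is therefore injective on the box, and its Jacobian has modulus $\gg\nu_1\cdots\nu_d$. By \eqref{thin}, the probability is
\[
\ll\frac1{\nu_1\cdots\nu_d}\prod_{k=1}^d\frac{\rho^2y^{n+1-k}}{\rho y^k}=\frac{\rho^dy^{d(n-d)}}{\nu_1\cdots\nu_d}\ll\prod_{i=1}^n\frac\rho{\nu_i+\rho}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{count}}
The degenerate points and the core were treated in \S\ref{decomp}. By Lemmas \ref{cell} and \ref{trans}, a shell contributes
\[
\ll T^\eps\sum_{\hat B}\frac{\rho^n}{\prod_i(\nu_i+\rho)}\Big(\frac1{|\hat B_n|+\rho}+\frac1{|\hat C_n|+\rho}\Big).
\]
Singular values are Lipschitz functions of the matrix. So each term changes by a bounded factor when $\hat B$ moves by $O(\rho)$. The sum is thus bounded by the corresponding integral over a fixed compact neighborhood $\Sigma'$ of $\Sigma$ with $1\notin\Sigma'$.

Now use $\prod\nu_i=|\Res(\hat B,\hat C)|$ and $x+\rho\geq x^\vartheta\rho^{1-\vartheta}$. If $K$ is large in terms of $\vartheta$, Lemma \ref{integ} shows that the integral is $O(\rho^{-(n+1)(1-\vartheta)})$. This is $O(T^\eps)$ for $\vartheta$ close to $1$. Summing over the $O(\log T)$ shells completes the proof. \qed

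\section{Application to the Subconvexity Problem}\label{s6}

\subsection{Distinct Cuspidal Components}
Suppose that the $\pi_j$ are pairwise non-isomorphic. By Proposition \ref{geo} and Theorem \ref{count},
\[
I(u,\Delta)\ll T^\eps\mathcal N(u),\qquad u\in\mathcal U,\quad R^{-2}\leq\Delta\leq1.
\]
Together with \eqref{N} and Proposition \ref{spec}, this gives
\begin{equation}\label{partial}
L^S(1/2,\pi\times\pi')\ll F^{1/2}T^\eps=T^{\theta_n+\eps},\qquad\theta_n=\frac{n^2(n+1)}{2(2n+1)}.
\end{equation}

\subsection{Completion of the General Case}
It remains to allow repeated components and to restore the Euler factors at $S$. As in \cite[\S5]{Yan23}, we deform $\pi$. A subharmonicity argument lets us do this without any uniformity in the deformation parameter.

\begin{proof}[Proof of Theorem \ref{B}]
Take any sequence of representations $\pi'$ as in the theorem, with $T\to\infty$. On the disc $|\lambda|\leq1/(4r)$, put
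\[
g_T(\lambda)=\max\Big(0,\ \frac1{\log T}\sum_{j=1}^m\log\big|L(1/2+ij\lambda,\pi_j\times\pi')\big|-\theta_n\Big).
\]
These functions are continuous and subharmonic, and they are uniformly bounded by the convexity bound. It suffices to show that $g_T(0)\to0$.

For all but finitely many real $\lambda$, the representations $\pi_j\otimes|\det|^{ij\lambda}$ are pairwise non-isomorphic. For each such fixed $\lambda$, the bound \eqref{partial} applies to their isobaric sum. The omitted Euler factors are a product of $O(1)$ terms $(1-cp^{-ij\lambda})^{-1}$. Whatever the value of $c\in\mathbb C$, such a term exceeds $\log T$ in modulus only on a subset of the real diameter of measure $O(1/\log T)$. Hence $g_T\to0$ in measure on the real diameter.

On each half-disc, $g_T$ is bounded by the Poisson integral of its boundary values. The harmonic measure of the circular arc, seen from $\lambda$, is $O(|\lambda|)$. Therefore $\limsup g_T(\lambda)\ll|\lambda|$ for nonreal $\lambda$. The sub-mean value inequality on the circle $|\lambda|=\delta_0$ and Fatou's lemma give $\limsup g_T(0)\ll\delta_0$. Letting $\delta_0\to0$ proves Theorem \ref{B}, and with it Theorem \ref{A}.
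\end{proof}

\end{document}
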